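\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title{A sharp Li--Yau inequality for enclosing surfaces\\ and its extremal sequences with $8\pi$ Willmore energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

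\begin{abstract}
We prove that a closed surface in $\R^3$ with Willmore energy $\mc W$ has at most $\mc W/4\pi$ times the area of any surface that encloses it, with equality only for round spheres. This follows from a sharp form of the boxing inequality, valid for all measures and in all dimensions, whose constant is the conformal volume of Li and Yau. The proof uses an area-minimizing filling of the enclosing surface in hyperbolic space. Below energy $8\pi$, the area ratio approaches its supremum $2$ exactly when the surfaces collapse to a double sphere. We also obtain the optimal constant in Simon's lower diameter bound, an isoperimetric theorem for the confined Willmore problem, and a dimension-free constant in the Meyers--Ziemer trace inequality.
\end{abstract}

\section{Introduction}

Let $\vec\Phi\colon\Sigma\to\R^3$ be a smooth immersion of a closed, connected surface, and let $\vec H$ be half the trace of its second fundamental form. Its \emph{area} and \emph{Willmore energy} are
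\[
\mc A(\vec\Phi)\coloneqq\int_\Sigma 1\dif\mathrm{vol},\qquad \mc W(\vec\Phi)\coloneqq\int_\Sigma|\vec H|^2\dif\mathrm{vol}.
\]
We write $\mu_{\vec\Phi}\coloneqq\vec\Phi_\#\mathrm{vol}$ for the induced measure on $\R^3$. Li--Yau \cite{LY} showed that the energy controls the multiplicity at each point:
\begin{equation}\label{eq:LY}
\mc W(\vec\Phi)\ge4\pi\cdot\#\vec\Phi^{-1}(y)\qquad\text{for all }y\in\R^3.
\end{equation}
This inequality is the origin of the threshold $8\pi$ in the Willmore problem. Conformal classes of a fixed genus cannot degenerate while the energy stays below $8\pi-\delta$, see \cite{KL,Riv,MN}. Scharrer--Schlierf--West \cite{SSW} described what happens at the threshold: after M\"obius transformations, a degenerating sequence of genus $p$ decomposes into two round spheres and $p+1$ catenoids. For Willmore minimizers with fixed area and vanishing enclosed volume, the two spheres coincide \cite[Corollary 1.6]{SSW}.

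These minimizers are embedded, so \eqref{eq:LY} does not see that they run twice around a sphere. To measure multiplicity in the large, we use the \emph{enclosing area}
\begin{equation}\label{eq:Astar}
\mc A^*(\vec\Phi)\coloneqq\inf\{P(\Omega),\ \Omega\subset\R^3\text{ bounded and open},\ \vec\Phi(\Sigma)\subset\Omega\},
\end{equation}
where $P$ denotes the perimeter. The ratio $\mc A/\mc A^*$ equals $1$ for convex surfaces, which is Archimedes' postulate. It is close to $j$ for $j$ nearly equal concentric spheres joined by small necks. Our first result says that \eqref{eq:LY} holds for this ratio, with the same constant. As in \cite[Appendix C]{SSW}, we identify an integral varifold with its weight measure $\mu$. We write $\mc W(\mu)=\int|\vec H|^2\dif\mu$, and $\Theta^2$ for the density.

\begin{thm}\label{thm:main}
Suppose $\mu$ is an integral $2$-varifold in $\R^3$ with $\vec H\in L^2(\mu;\R^3)$ and $\Theta^2(\mu,\infty)=0$. Then every bounded open set $\Omega\subset\R^3$ of finite perimeter satisfies
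\begin{equation}\label{eq:main}
4\pi\,\mu(\Omega)\le\mc W(\mu)\,P(\Omega).
\end{equation}
In particular, every smooth immersion $\vec\Phi$ of a closed, connected surface satisfies
\begin{equation}\label{eq:ratio}
\mc W(\vec\Phi)\ge4\pi\,\frac{\mc A(\vec\Phi)}{\mc A^*(\vec\Phi)},
\end{equation}
and equality holds if and only if $\vec\Phi$ parametrizes a round sphere.
\end{thm}

There is no assumption on the topology of the surface or on the shape of $\Omega$. The closest earlier result is due to M\"uller--R\"oger \cite{MR}, who proved \eqref{eq:main} when $\Omega$ is a ball containing the surface. In that case one can test the first variation with the position vector. Other containers were studied by Pozzetta \cite{Poz}. With a non-sharp constant, \eqref{eq:main} follows from Simon's area growth estimate \cite{Sim} and Gustin's boxing inequality \cite{Gus}. The covering argument behind the latter loses a constant factor, so it cannot detect the threshold $8\pi$.

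\subsection{The sharp boxing inequality}

Theorem \ref{thm:main} is a special case of a statement about arbitrary measures. For $n\ge1$ and a Radon measure $\mu$ on $\R^{n+1}$, define the \emph{conformal volume}
\begin{equation}\label{eq:Vc}
V_c(\mu)\coloneqq\sup_{y\in\R^{n+1},\,t>0}\ \int\Bigl(\frac{2t}{t^2+|q-y|^2}\Bigr)^n\dif\mu(q).
\end{equation}
For a hypersurface, this is the supremum of the areas of its M\"obius images in $\Sp^{n+1}$, as introduced in \cite{LY}.

\begin{thm}\label{thm:box}\leavevmode
\begin{enumerate}[label=\alph*)]
\item Suppose $\mu$ is a Radon measure on $\R^{n+1}$ with $V_c(\mu)<\infty$, and $\Omega\subset\R^{n+1}$ is a bounded open set of finite perimeter. Then
\begin{equation}\label{eq:box}
|\Sp^n|\,\mu(\Omega)\le V_c(\mu)\,P(\Omega).
\end{equation}
The constant $|\Sp^n|$ is optimal.
\item Suppose $0<\Lambda<\infty$, and $\mu_k\to\mu$ as Radon measures with $V_c(\mu_k)\le\Lambda$. Let $\Omega_k$ be open subsets of a fixed ball such that $\inf_k|\Omega_k|>0$ and
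\[
\lim_{k\to\infty}\bigl[\Lambda P(\Omega_k)-|\Sp^n|\,\mu_k(\Omega_k)\bigr]=0.
\]
Then $\mu=\frac{\Lambda}{|\Sp^n|}\mc H^n\mres S$ for a round $n$-sphere $S$.
\end{enumerate}
\end{thm}

The kernels in \eqref{eq:Vc} are indexed by the points $(y,t)$ of hyperbolic space. To prove \eqref{eq:box}, it suffices to superpose them, with total weight at most $P(\Omega)$, so that the result is at least $|\Sp^n|$ on $\Omega$. We place the weight on an area-minimizing hypersurface spanning $\partial\Omega$. The lower bound at a point $q\in\Omega$ then comes from the fact that this hypersurface separates $q$ from $\infty$, together with the isoperimetric inequality on $\Sp^{2n+2}$.

Area-minimizing hypersurfaces with prescribed ideal boundary go back to Anderson \cite{And}. Bernstein \cite{Ber} related them to the conformal volume, and Bernstein--Ketover \cite{BK} used minimal fillings of a surface to bound its Willmore energy from below. Here it is the container that is filled, not the surface. The way we bound the total weight is modelled on Ilmanen's elliptic regularization \cite{Ilm}.

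\subsection{Extremal sequences with \texorpdfstring{$8\pi$}{8pi} Willmore energy}

If $\mc W(\vec\Phi)<8\pi$, then $\vec\Phi$ is an embedding by \eqref{eq:LY}, and $\mc A<2\mc A^*$ by \eqref{eq:ratio}. The next theorem identifies the sequences for which this bound is asymptotically attained. We write $\mc V$ for the enclosed volume.

\begin{thm}\label{thm:8pi}
Suppose $\vec\Phi_k\colon\Sigma_k\to\R^3$ are smooth immersions of closed, connected surfaces of arbitrary genera with $\mc W(\vec\Phi_k)<8\pi$. Normalize them by $\mc A(\vec\Phi_k)=8\pi$ and $\int_{\Sigma_k}\vec\Phi_k\dif\mathrm{vol}=0$. Then the following are equivalent:
\begin{enumerate}[label=\roman*)]
\item $\mc A(\vec\Phi_k)/\mc A^*(\vec\Phi_k)\to2$;
\item $\mc V(\vec\Phi_k)\to0$;
\item $\mu_{\vec\Phi_k}\to2\,\mc H^2\mres\Sp^2$.
\end{enumerate}
\end{thm}

Sequences satisfying ii) exist in every fixed genus \cite{Sch,KM}. Hence, in every genus, the supremum of $\mc A/\mc A^*$ on $\{\mc W<8\pi\}$ equals $2$. In particular, the degenerating minimizers of \cite[Corollary 1.6]{SSW} are asymptotically extremal for \eqref{eq:ratio}.

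\subsection{Applications}

Simon's lemma \cite[Lemma 1.1]{Sim} states that $\sqrt{\mc A/\mc W}\le\diam\vec\Phi(\Sigma)\le C\sqrt{\mc A\,\mc W}$. By recent work of Topping \cite{Top} and Miura \cite{Miu}, the best constant in the upper bound is $C=1/\pi$. We obtain the best constant in the lower bound.

\begin{cor}\label{cor:diam}
Let $w$ be the mean width of the convex hull of $\vec\Phi(\Sigma)$. Then
\[
\diam\vec\Phi(\Sigma)\ge w\ge2\sqrt{\mc A(\vec\Phi)/\mc W(\vec\Phi)}.
\]
The second inequality is an equality only for round spheres.
\end{cor}

For a bounded open set $\Omega\subset\R^3$, let $\Lambda_\Omega$ be the infimum of $\mc W/\mc A$ among closed, connected surfaces immersed in $\overline\Omega$. This is the critical weight for the confined functional $\mc W-\Lambda\mc A$, cf.\ \cite{Poz}. Among containers of given boundary area, it is smallest for the ball.

\begin{cor}\label{cor:conf}
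If $\Omega\neq\emptyset$ has $C^2$ boundary, then $\Lambda_\Omega\ge4\pi/P(\Omega)$. Equality holds if and only if $\Omega$ is a ball.
\end{cor}

By M\"obius invariance, Theorem \ref{thm:main} carries over to hyperbolic three-space.

\begin{cor}\label{cor:hyp}
Suppose a closed surface $\Sigma$ is immersed in a bounded open set $\Omega\subset\Hy^3$ of finite perimeter. Then, with all quantities taken in the hyperbolic metric,
\[
4\pi\,\mc A\le P(\Omega)\int_\Sigma(|\vec H|^2-1)\dif\mathrm{vol}.
\]
\end{cor}

Finally, we obtain the trace inequality of Meyers--Ziemer \cite{MZ} with a constant that does not depend on the dimension. Let $\omega_n$ be the volume of the unit $n$-ball.

\begin{cor}\label{cor:MZ}
Suppose $\mu$ is a Radon measure on $\R^{n+1}$ with $\mu(B_r(y))\le\theta\,\omega_nr^n$ for all balls. Then every $u\in C_c^1(\R^{n+1})$ satisfies
\[
\int|u|\dif\mu\le\frac{V_c(\mu)}{|\Sp^n|}\int|\nabla u|\dif y\le\theta\int|\nabla u|\dif y.
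\]
\end{cor}

Our results are confined to codimension one, and they do not extend the classification of \cite{SSW} to higher codimension. That extension needs a lower energy bound such as $\mc W>6\pi$ for all surfaces of positive genus. Such a bound is now known for tori \cite{Tori}, but we do not prove it in general. Corollary \ref{cor:diam} itself fails in higher codimension: the Veronese surface in $\Sp^4\subset\R^5$ has $\mc A=\mc W$ and diameter $\sqrt3$.

\subsection{Structure of the article}
\begin{itemize}
\item In Section \ref{sec:Vc}, we bound the conformal volume by the Willmore energy and characterize round spheres by the set on which the supremum \eqref{eq:Vc} is attained.
\item In Section \ref{sec:fill}, we construct the minimal filling and the weight that it carries.
\item In Section \ref{sec:proof}, we prove Theorem \ref{thm:box}. The key step is Proposition \ref{prop:cover}. It relies on a weighted isoperimetric inequality, proved in Appendix \ref{app}.
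\item In Section \ref{sec:appl}, we deduce Theorems \ref{thm:main} and \ref{thm:8pi} and the corollaries.
\end{itemize}

\section{The conformal volume}\label{sec:Vc}

Throughout, $m\coloneqq n+1\ge2$. Points of $\Hy\coloneqq\R^m\times(0,\infty)$ are written $x=(y,t)$, and we set $\pr(x)\coloneqq y$. We identify $q\in\R^m$ with $(q,0)$, and $B_r$ denotes a Euclidean ball centered at the origin. Define
\[
k_q(x)\coloneqq\Bigl(\frac{2t}{|x-q|^2}\Bigr)^n,\qquad a_\mu(x)\coloneqq\int k_q(x)\dif\mu(q),
\]
so that $V_c(\mu)=\sup_\Hy a_\mu$. Evaluating $a_\mu$ at $(y,r)$ gives
\begin{equation}\label{eq:growth}
\mu(B_r(y))\le V_c(\mu)\,r^n.
\end{equation}
The kernel $k_q$ decays like $|q|^{-2n}$. Hence, by \eqref{eq:growth}, if $\mu_k\to\mu$ and $\sup_kV_c(\mu_k)<\infty$, then $a_{\mu_k}\to a_\mu$ locally uniformly in $\Hy$.

\subsection{Comparison with the Willmore energy}

For smooth surfaces, the following lemma is due to Li--Yau \cite{LY}.

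\begin{lemma}\label{lem:LY}
If $n=2$ and $\mu$ is as in Theorem \ref{thm:main}, then $V_c(\mu)\le\mc W(\mu)$.
\end{lemma}
\begin{proof}
Fix $x=(y,t)$ and let $X(q)\coloneqq2(q-y)/(t^2+|q-y|^2)$. Then $\Div_\mu X(q)=k_q(x)+|X^\perp(q)|^2$. Let $\chi$ be a cutoff function with $1_{B_R}\le\chi\le1_{B_{2R}}$ and $|\nabla\chi|\le2/R$. Since $\Theta^2(\mu,\infty)=0$, we have $\int|\nabla\chi||X|\dif\mu\to0$ as $R\to\infty$. Moreover, $\vec H$ is normal almost everywhere \cite[5.8]{Bra}. Testing the first variation with $\chi X$, we get
\begin{align*}
\int\chi\bigl(k_q(x)+|X^\perp|^2\bigr)\dif\mu&=-2\int\chi\langle\vec H,X^\perp\rangle\dif\mu+o(1)\\
&\le\mc W(\mu)+\int\chi|X^\perp|^2\dif\mu+o(1).
\end{align*}
We cancel the common term and let $R\to\infty$.
\end{proof}

\subsection{The set of maximum points}

\begin{lemma}\label{lem:max}
For every round $n$-sphere $S\subset\R^m$, it holds $V_c(\mc H^n\mres S)=|\Sp^n|$. Conversely, suppose $0<\Lambda<\infty$, $V_c(\mu)\le\Lambda$, and $\pr(\{a_\mu=\Lambda\})$ has positive Lebesgue measure. Then $\mu=\frac\Lambda{|\Sp^n|}\mc H^n\mres S$ for a round sphere $S$.
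\end{lemma}
\begin{proof}
In this proof, $\Hy$ carries the hyperbolic metric $h=t^{-2}|\mathrm dx|^2$. We have $k_q=e^{-nb_q}$, where $b_q$ is a Busemann function of the ideal point $q$. Thus $|\mathrm db_q|=1$ and $\nabla^2e^{b_q}=e^{b_q}h$, which gives
\begin{equation}\label{eq:hess}
\nabla^2a_\mu=n\int k_q\bigl[(n+1)\,\mathrm db_q\otimes\mathrm db_q-h\bigr]\dif\mu(q),\qquad\Delta a_\mu=-n\,a_\mu.
\end{equation}

Suppose first that $\mu$ is concentrated on the ideal boundary of a totally geodesic hyperplane $\Pi$. For $q$ in this boundary, $\nabla b_q$ is tangent to $\Pi$. By \eqref{eq:hess}, $a_\mu|_\Pi$ is harmonic on $\Pi$; it is the Poisson integral of $\mu$. Solving $\nabla^2e^{b_q}=e^{b_q}h$ along the geodesics normal to $\Pi$, we find
\begin{equation}\label{eq:cosh}
a_\mu(x)=\cosh^{-n}\bigl(\dist(x,\Pi)\bigr)\,a_\mu(x'),
\end{equation}
where $x'\in\Pi$ is the point nearest to $x$. If $\mu=\mc H^n\mres S$, then $\Pi$ is the hemisphere over $S$. The harmonic function $a_\mu|_\Pi$ is rotationally symmetric and equals $|\Sp^n|$ at the top point, so it is constant. This proves the first claim.

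For the converse, let $Z\coloneqq\{a_\mu=\Lambda\}$. Every point of $Z$ is a maximum point of $a_\mu$. If $\nabla^2a_\mu$ has rank at least two at such a point, then $Z\subset\{\mathrm da_\mu=0\}$ lies locally in a submanifold of dimension $m-1$. The projection of countably many such submanifolds is a null set. Hence there is $x\in Z$ at which the rank is at most one. As the trace equals $-n\Lambda$, there is a unit vector $e$ at $x$ with $\nabla^2a_\mu(e,e)=-n\Lambda$. By \eqref{eq:hess}, $\mathrm db_q(e)=0$ for $\mu$-a.e.\ $q$. This means that $\mu$ is concentrated on the ideal boundary $S$ of the hyperplane $\Pi$ through $x$ orthogonal to $e$.

By \eqref{eq:cosh}, $Z\subset\Pi$. Since $\pr(Z)$ has positive measure, $\Pi$ is not vertical, so $S$ is a round sphere. The strong maximum principle gives $a_\mu\equiv\Lambda$ on $\Pi$. A measure on $S$ is determined by its Poisson integral, and the claim follows.
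\end{proof}

\section{Minimal fillings of the container}\label{sec:fill}

From now on, all normals, divergences, and Hausdorff measures are Euclidean. We use the basic theory of sets of finite perimeter \cite{Mag}, but no regularity theory.

Fix $R\ge1$, an open set $\Omega\subset B_R\subset\R^m$ of finite perimeter, and $\eps\in(0,1)$. A \emph{competitor} is a bounded set $F\subset\Hy$ of finite perimeter such that
\[
F\cap\{t<\eps\}=\Omega\times(0,\eps).
\]
We write $\nu$ for its outer unit normal and $\nu_t\coloneqq\langle\nu,e_t\rangle$ for the vertical component. We set
\[
N(F)\coloneqq\partial^*F\cap\{t\ge\eps\},\qquad\mc F(F)\coloneqq\int_{N(F)}t^{-m}\dif\mc H^m.
\]
Thus $\mc F(F)$ is the hyperbolic area of $N(F)$. Notice that $N(F)$ may contain a part of $\{t=\eps\}$.

\subsection{Existence and barriers}

\begin{lemma}\label{lem:exist}
There is a competitor $F_\eps\subset B_{3R}$ that minimizes $\mc F$ among all competitors. For each $q\in\Omega$, it contains the half-ball $B_\delta(q)\cap\Hy$ with $\delta=\dist(q,\partial\Omega)$, up to a null set.
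\end{lemma}
\begin{proof}
For $q\in\R^m$, the vector field $\zeta_q(x)\coloneqq t^{-m}\frac{x-q}{|x-q|}$ is divergence free in $\Hy$.

Let $F$ be a competitor and $s\in(2R,3R)$. Then $F\setminus B_s\subset\{t\ge\eps\}$. For almost every such $s$, the divergence theorem for $\zeta_0$ on this set gives
\[
\int_{F\cap\partial B_s}t^{-m}\dif\mc H^m\le\int_{N(F)\setminus B_s}t^{-m}\dif\mc H^m,
\]
that is, $\mc F(F\cap B_s)\le\mc F(F)$. So there is a minimizing sequence in $B_{3R}$, and its perimeters are bounded. Up to an additive constant, $\mc F$ is the weighted perimeter in the open set $\{t>\eps/2\}$. It is therefore lower semicontinuous under $L^1$-convergence, and a minimizer $F_\eps\subset B_{3R}$ exists.

Now let $q\in\Omega$, $0<s<\delta$, and $D\coloneqq B_s(q)\cap\Hy$. Then $F_\eps\cup D$ is a competitor and $D\setminus F_\eps\subset\{t\ge\eps\}$. For almost every $s$, the divergence theorem for $\zeta_q$ on $D\setminus F_\eps$ gives
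\[
0\le\mc F(F_\eps\cup D)-\mc F(F_\eps)=\int_{D\cap\partial^*F_\eps}t^{-m}\Bigl(\Bigl\langle\nu,\frac{x-q}{|x-q|}\Bigr\rangle-1\Bigr)\dif\mc H^m.
\]
Hence $\nu$ is radial in $D$, so $1_{F_\eps}$ is a function of $|x-q|$ there. It equals $1$ on $D\cap\{t<\eps\}$, and thus on all of $D$.
\end{proof}

\subsection{The weight carried by the filling}

Let $N_\eps\coloneqq N(F_\eps)$ and define the measure
\begin{equation}\label{eq:sigma}
\sigma_\eps\coloneqq\frac{m\,\nu_t^2}{t}\,\mc H^m\mres N_\eps.
\end{equation}
For a smooth vector field $Y$ on $\Hy$, we set
\[
L(Y)\coloneqq\int_{N_\eps}\Bigl(\Div_{N_\eps}Y-\frac{m\,\nu_t}t\langle Y,\nu\rangle\Bigr)\dif\mc H^m.
\]
The integrand equals $t^{-m}\Div_{N_\eps}(t^mY)+\langle\nabla t^{-m},t^mY\rangle$. So $L(Y)$ is the first variation of the hyperbolic area of $N_\eps$ in the direction $t^mY$.

\begin{lemma}\label{lem:var}
If $Y$ vanishes on $\{t=\eps\}$, then $L(Y)=0$. Moreover,
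\begin{equation}\label{eq:mass}
\sigma_\eps(\Hy)\le P(\Omega),\qquad\mc H^m(N_\eps)\le6R\,P(\Omega).
\end{equation}
\end{lemma}
\begin{proof}
Suppose $Y=0$ on $\{t=\eps\}$. We may assume that $Y$ has bounded support. The flow of $t^mY$ on $\{t\ge\eps\}$, extended by the identity below, maps $F_\eps$ to competitors. Hence $L(Y)=0$.

For $s\ge0$, let $\Psi_s(y,t)\coloneqq(y,t+st^m)$. This map pushes the cylinder $\Omega\times(0,\eps)$ upwards, so $\Psi_s(F_\eps)$ is a competitor, and
\[
\mc F(\Psi_s(F_\eps))=\int_{\Psi_s(N_\eps)}t^{-m}\dif\mc H^m+P(\Omega)\int_\eps^{\eps+s\eps^m}t^{-m}\dif t.
\]
The right derivative at $s=0$ is nonnegative. It equals $L(e_t)+P(\Omega)=P(\Omega)-\sigma_\eps(\Hy)$, which proves the first bound.

Finally, $L((t-\eps)e_t)=0$ gives $\int_{N_\eps}(1-\nu_t^2)\dif\mc H^m\le m\int_{N_\eps}\nu_t^2\dif\mc H^m$. Since $t\le3R$ on $N_\eps$,
\[
\mc H^m(N_\eps)\le(m+1)\int_{N_\eps}\nu_t^2\dif\mc H^m\le\frac{m+1}m\,3R\,\sigma_\eps(\Hy)\le6R\,P(\Omega).\qedhere
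\]
\end{proof}

\section{Proof of Theorem \ref{thm:box}}\label{sec:proof}

\subsection{The filling covers the container}

We need the following weighted isoperimetric inequality. Its proof is given in Appendix \ref{app}.

\begin{lemma}\label{lem:iso}
Suppose $E\subset\R^{2m+1}$ has finite perimeter and $B_{r_1}\subset E\subset B_{r_2}$ for some $0<r_1<r_2$. Then there is $\rho\in[r_1,r_2]$ such that
\[
\int_{\partial^*E}\frac{\rho^{2m}}{(\rho^{2m}+|z|^{2m})^2}\dif\mc H^{2m}(z)\ge\frac{|\Sp^{2m-1}|}{2m}.
\]
\end{lemma}

The right-hand side is the value of the integral on a hyperplane through the origin.

\begin{prop}\label{prop:cover}
For every $q\in\Omega$, it holds
\[
\liminf_{\eps\to0}\int_\Hy k_q\dif\sigma_\eps\ge|\Sp^n|.
\]
\end{prop}
\begin{proof}
Let $\delta\coloneqq\dist(q,\partial\Omega)$. Constants $C$ may depend on $m$, $R$, $\delta$, and $P(\Omega)$, but not on $\eps$. We abbreviate
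\[
r\coloneqq|x-q|,\qquad\nu_r\coloneqq\frac{\langle\nu,x-q\rangle}r,\qquad\xi\coloneqq\frac{r\,\nu_t}t.
\]
By \eqref{eq:sigma} and $m=n+1$,
\begin{equation}\label{eq:J}
\int_\Hy k_q\dif\sigma_\eps=2^nm\int_{N_\eps}\frac{t^m}{r^{2m}}\,\xi^2\dif\mc H^m.
\end{equation}

\emph{Step 1: A lower bound for a weighted area.} We rotate $F_\eps$ about $\{t=0\}$ and consider
\[
E\coloneqq\{(y,v)\in\R^m\times\R^{m+1},\ (q+y,|v|)\in F_\eps\}.
\]
The set $\{v=0\}$ is $\mc H^{2m}$-null. Hence $E$ has finite perimeter, and for every continuous function $f$,
\[
\int_{\partial^*E}f(|z|)\dif\mc H^{2m}(z)=|\Sp^m|\int_{\Hy\cap\partial^*F_\eps}f(r)\,t^m\dif\mc H^m.
\]
By Lemma \ref{lem:exist}, $B_\delta\subset E\subset B_{4R}$ up to null sets. The part of $\partial^*F_\eps$ in $\{0<t<\eps\}$ has area $\eps P(\Omega)$. So Lemma \ref{lem:iso} provides $\rho=\rho(\eps)\in[\delta,4R]$ with
\begin{equation}\label{eq:step1}
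\int_{N_\eps}\frac{\rho^{2m}\,t^m}{(\rho^{2m}+r^{2m})^2}\dif\mc H^m\ge\frac{|\Sp^{2m-1}|}{2m\,|\Sp^m|}-C\eps.
\end{equation}

\emph{Step 2: The first variation.} With this $\rho$, define
\[
g\coloneqq\frac{t^m}{\rho^{2m}+r^{2m}},\qquad\varphi\coloneqq\frac{r^{2m}}{\rho^{2m}+r^{2m}},\qquad Y\coloneqq g\cdot(x-q).
\]
Then $\nabla g=mg\bigl(\frac{e_t}t-2\varphi\frac{x-q}{r^2}\bigr)$, and therefore
\begin{align*}
\Div_{N_\eps}Y&=mg+\langle\nabla g,x-q\rangle-\langle\nabla g,\nu\rangle\,r\nu_r=mg\bigl(2-2\varphi-\xi\nu_r+2\varphi\nu_r^2\bigr),\\
\frac{m\nu_t}t\langle Y,\nu\rangle&=mg\,\xi\nu_r.
\end{align*}
Completing the square in $\nu_r$, we obtain
\[
L(Y)=2m\int_{N_\eps}g\bigl(1-\varphi-\xi\nu_r+\varphi\nu_r^2\bigr)\dif\mc H^m\ge2m\int_{N_\eps}g\Bigl(1-\varphi-\frac{\xi^2}{4\varphi}\Bigr)\dif\mc H^m.
\]
On the other hand, $(1-\eps/t)Y$ vanishes on $\{t=\eps\}$, so $L(Y)=\eps L(Y/t)$ by Lemma \ref{lem:var}. Since $m\ge2$, both $D(Y/t)$ and $Y/t^2$ are bounded by $C$ on $B_{3R}\cap\Hy$. Together with \eqref{eq:mass}, this gives $|L(Y)|\le C\eps$. Inserting the definitions of $g$ and $\varphi$, we arrive at
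\begin{equation}\label{eq:step2}
\int_{N_\eps}\frac{t^m}{r^{2m}}\,\xi^2\dif\mc H^m\ge4\int_{N_\eps}\frac{\rho^{2m}\,t^m}{(\rho^{2m}+r^{2m})^2}\dif\mc H^m-C\eps.
\end{equation}

\emph{Step 3: Conclusion.} Combining \eqref{eq:J}, \eqref{eq:step1}, and \eqref{eq:step2} yields
\[
\int_\Hy k_q\dif\sigma_\eps\ge\frac{2^m|\Sp^{2m-1}|}{|\Sp^m|}-C\eps=|\Sp^{n}|-C\eps.
\]
In the last step, we used $|\Sp^m||\Sp^{m-1}|=2(2\pi)^m/(m-1)!=2^m|\Sp^{2m-1}|$.
\end{proof}

\subsection{The inequality}

\begin{proof}[Proof of Theorem \ref{thm:box} a)]
By Proposition \ref{prop:cover}, Fatou's lemma, Tonelli's theorem, and \eqref{eq:mass},
\begin{equation}\label{eq:chain}
|\Sp^n|\,\mu(\Omega)\le\liminf_{\eps\to0}\int_\Hy a_\mu\dif\sigma_\eps\le V_c(\mu)\,P(\Omega).
\end{equation}
For optimality, take $\mu=\mc H^n\mres\Sp^n$ and $\Omega=B_s$ with $s\searrow1$, and use Lemma \ref{lem:max}.
\end{proof}

\subsection{Rigidity}

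\begin{proof}[Proof of Theorem \ref{thm:box} b)]
Choose $R\ge1$ with $\Omega_k\subset B_R$ for all $k$, and let $v\coloneqq\inf_k|\Omega_k|>0$. By \eqref{eq:growth}, the numbers $\mu_k(\Omega_k)$ are bounded. After discarding finitely many $k$, so are the perimeters $P(\Omega_k)$.

By \eqref{eq:chain}, we can choose $\eps_k$ so small that the filling $N_k$ of $\Omega_k$ with parameter $\eps_k$ and its weight $\sigma_k$ satisfy $\int a_{\mu_k}\dif\sigma_k\ge|\Sp^n|\mu_k(\Omega_k)-1/k$. Since $\sigma_k(\Hy)\le P(\Omega_k)$, it follows that
\begin{equation}\label{eq:conc}
0\le\int_\Hy(\Lambda-a_{\mu_k})\dif\sigma_k\to0.
\end{equation}
For $\eta,\tau>0$, consider the compact set
\[
K_{\eta,\tau}\coloneqq\{x\in\overline{B_{3R}},\ t\ge\tau,\ a_\mu(x)\ge\Lambda-\eta\}.
\]
Recall that $a_{\mu_k}\to a_\mu$ locally uniformly. Hence $a_\mu\le\Lambda$, and \eqref{eq:conc} gives $\sigma_k(\{t\ge\tau\}\setminus K_{\eta,\tau})\to0$. On $N_k$, we have $\nu_t^2\dif\mc H^m=\frac tm\dif\sigma_k$. The Cauchy--Schwarz inequality and \eqref{eq:mass} therefore imply
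\[
\limsup_{k\to\infty}\int_{N_k\setminus K_{\eta,\tau}}|\nu_t|\dif\mc H^m\le C\sqrt\tau,
\]
where $C$ does not depend on $\eta$ or $\tau$.

The divergence theorem for the field $f(y)e_t$ shows that $\int_{N_k}f(y)\,\nu_t\dif\mc H^m=\int_{\Omega_k}f\dif y$ for smooth $f$, and hence for bounded Borel functions $f$. Taking for $f$ the indicator function of $\R^m\setminus\pr(K_{\eta,\tau})$, we get
\[
|\Omega_k\setminus\pr(K_{\eta,\tau})|\le\int_{N_k\setminus K_{\eta,\tau}}|\nu_t|\dif\mc H^m.
\]
Fix $\tau$ with $C\sqrt\tau\le v/2$. Then $|\pr(K_{\eta,\tau})|\ge v/2$ for all $\eta>0$. As $\eta\searrow0$, the compact sets $K_{\eta,\tau}$ decrease to a subset of $\{a_\mu=\Lambda\}$. So $|\pr(\{a_\mu=\Lambda\})|\ge v/2$, and Lemma \ref{lem:max} finishes the proof.
\end{proof}

\section{Applications to the Willmore energy}\label{sec:appl}

We will use two operations that do not increase the perimeter of an admissible set $\Omega$ in \eqref{eq:Astar}. The first is intersection with an open ball that contains $\vec\Phi(\Sigma)$. The second is union with a bounded component $U$ of $\R^3\setminus\vec\Phi(\Sigma)$. Indeed, $\partial U\subset\Omega$, so near each point $\Omega\cup U$ agrees either with $\Omega$ or with $\R^3$.

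\subsection{The enclosing area}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Inequality \eqref{eq:main} follows from Theorem \ref{thm:box} a) and Lemma \ref{lem:LY}. Taking $\mu=\mu_{\vec\Phi}$ gives \eqref{eq:ratio}. For a round sphere, $\mc W=4\pi$ and $\mc A^*\le\mc A$, so equality holds.

Conversely, assume equality in \eqref{eq:ratio}. The image of a smooth closed immersed surface separates $\R^3$ by \cite{Fei}, so its complement has a bounded component $U$. Choose a minimizing sequence $\Omega_k$ for \eqref{eq:Astar} that contains $U$ and lies in a fixed ball. Theorem \ref{thm:box} b), applied with $\mu_k=\mu_{\vec\Phi}$ and $\Lambda=\mc W(\vec\Phi)$, shows that $\vec\Phi(\Sigma)$ is a round sphere. Then $\vec\Phi$ is a covering of this sphere by a connected surface, and hence a diffeomorphism onto it.
\end{proof}

\subsection{Collapse to the double sphere}

\begin{proof}[Proof of Theorem \ref{thm:8pi}]
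Write $\mu_k\coloneqq\mu_{\vec\Phi_k}$, and let $U_k$ be the region enclosed by the embedded surface $\vec\Phi_k(\Sigma_k)$. By \cite[Lemma 1.1]{Sim}, all these surfaces lie in a fixed ball. It suffices to prove the equivalence along a subsequence of any given subsequence.

By the compactness theorem for integral varifolds \cite{All}, we may thus assume that $\mu_k$ converges to an integral varifold $\mu$ with mass $8\pi$, barycenter $0$, and $\mc W(\mu)\le8\pi$. We may also assume $U_k\to U$ in $L^1$. Let $\theta$ be the multiplicity of $\mu$. By White's theorem \cite{Whi}, varifold convergence of closed surfaces with bounded first variation implies convergence of the associated chains modulo $2$. Hence
\begin{equation}\label{eq:parity}
\partial^*U=\{\theta\text{ is odd}\}\quad\text{up to an $\mc H^2$-null set}.
\end{equation}

We claim that iii) holds whenever $G\coloneqq\{\Theta^2(\mu,\cdot)\ge2\}$ has positive measure. The monotonicity identity \cite{Sim}, see also \cite[Appendix C]{SSW}, reads
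\[
4\pi\,\Theta^2(\mu,q_0)+\int\Bigl|\vec H(q)+2\frac{(q-q_0)^\perp}{|q-q_0|^2}\Bigr|^2\dif\mu(q)=\mc W(\mu).
\]
It shows that $\theta\le2$, that $\mc W(\mu)=8\pi$, and that the integral vanishes for $q_0\in G$. By Fubini's theorem, for $\mu$-a.e.\ $q$, almost all of $G$ lies in
\[
S_q\coloneqq\{q_0\in\R^3,\ |q-q_0|^2\vec H(q)+2(q-q_0)^\perp=0\}.
\]
This set is a sphere through $q$ of radius $1/|\vec H(q)|$, or a plane through $q$ if $\vec H(q)=0$. Two distinct such sets meet in an $\mc H^2$-null set. So $S_q$ is one and the same set $S$ for $\mu$-a.e.\ $q$. Hence $\mu$ is concentrated on $S$ and $|\vec H|$ is constant. Since $\mc W(\mu)=\mu(\R^3)=8\pi$, $S$ is a unit sphere and $\theta=2$ almost everywhere on it. Its center is the barycenter $0$. This proves the claim.

By \eqref{eq:parity}, ii) holds if and only if $\theta$ is even almost everywhere. By the claim, this is equivalent to iii).

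Assume iii) and let $s>1$. The union of $B_s$ with a thin neighborhood of $\overline{U_k}$ is admissible in \eqref{eq:Astar}. Therefore
\[
\mc A^*(\vec\Phi_k)\le4\pi s^2+\mu_k(\R^3\setminus B_s)\to4\pi s^2.
\]
Since $\mc A^*(\vec\Phi_k)>4\pi$ by \eqref{eq:ratio}, i) follows.

Finally, assume that i) holds but iii) does not. Then ii) fails, so $|U|>0$. Choose admissible sets $\Omega_k\supset U_k$ in a fixed ball with $P(\Omega_k)\to4\pi$. Theorem \ref{thm:box} b) applies with $\Lambda=8\pi$ and shows that $\mu$ is a round sphere of multiplicity two. By the claim, this gives iii), a contradiction.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:diam}]
Let $K$ be the convex hull. Each of its widths is at most the diameter. Minkowski's inequality for convex bodies gives $\mc A^*(\vec\Phi)\le P(K)\le\pi w^2$. So the assertion follows from \eqref{eq:ratio} and its equality case.
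\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conf}]
The open $1/k$-neighborhoods $\Omega_k$ of $\overline\Omega$ satisfy $P(\Omega_k)\to P(\Omega)$, so the inequality follows from \eqref{eq:main}. For a ball, equality is attained by its boundary.

Conversely, suppose $\vec\Phi_k$ take values in $\overline\Omega$ and $\mc W(\vec\Phi_k)/\mc A(\vec\Phi_k)\to4\pi/P(\Omega)$. We apply Theorem \ref{thm:box} b) with $\Lambda=1$ to a convergent subsequence of $\mu_{\vec\Phi_k}/\mc W(\vec\Phi_k)$. This yields a ball $B$ with $\partial B\subset\overline\Omega$. Comparing total masses gives $P(B)=P(\Omega)$. The boundary of $\overline\Omega\cup\overline B$ is contained in $\partial\Omega$, so the isoperimetric inequality forces $\Omega\subset B$. Thus $\partial B\subset\partial\Omega$. Since the two areas agree, $\Omega=B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
We work in the Poincar\'e ball model. By conformal invariance, the integral in the statement equals the Euclidean energy $\mc W(\vec\Phi)$. For $p\in\Sp^2$, we invert both the surface and $\Omega$ in the unit sphere around $p$ and apply \eqref{eq:main}. This gives
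\[
4\pi\int\frac{\dif\mu_{\vec\Phi}(q)}{|q-p|^4}\le\mc W(\vec\Phi)\int_{\partial^*\Omega}\frac{\dif\mc H^2(q)}{|q-p|^4}.
\]
We integrate over $p$ and use that $\frac1\pi\int_{\Sp^2}|q-p|^{-4}\dif\mc H^2(p)=4(1-|q|^2)^{-2}$ is the hyperbolic area density.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MZ}]
The first inequality follows from \eqref{eq:box} for the sets $\{|u|>s\}$ and the coarea formula. The kernel in \eqref{eq:Vc} is a decreasing function of $|q-y|$. By the layer cake formula, its $\mu$-integral is thus at most $\theta$ times its integral over a hyperplane through $y$. The latter equals $|\Sp^n|$ by stereographic projection.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:iso}}\label{app}

We slice by spheres and reduce to a one-dimensional problem, as is customary for isoperimetric inequalities in products, cf.\ \cite{BM}.

\begin{proof}[Proof of Lemma \ref{lem:iso}]
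By mollification, there are smooth open sets $E_j$ with $B_{r_1-1/j}\subset E_j\subset B_{r_2+1/j}$ whose perimeter measures converge weakly to that of $E$, see \cite[Theorem 13.8]{Mag}. After a small generic translation, $|z|$ is a Morse function on $\partial E_j$. The assertion passes to the limit along a subsequence for which the radii $\rho_j$ converge. So we may assume that $E$ is smooth and that $|z|$ is a Morse function on $\partial E$.

The fraction of the sphere $\partial B_r$ covered by $E$ is then continuous in $r$. We choose $\rho\in[r_1,r_2]$ for which it equals $1/2$, and rescale so that $\rho=1$. Let $d\coloneqq2m-1$, $E_s\coloneqq\{e\in\Sp^{2m},\ \exp(s)\,e\in E\}$, and
\[
\beta(s)\coloneqq\frac{|E_s|-\frac12|\Sp^{2m}|}{|\Sp^d|},\qquad\ell(s)\coloneqq\frac{\mc H^d(\partial E_s)}{|\Sp^d|},\qquad T(s)\coloneqq\tanh(ms).
\]
Then $\beta(0)=0$.

Let $\nu_r$ be the radial component of the outer normal of $E$. For all but finitely many $s$,
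\[
|\Sp^d|\,\beta'(s)=-\int_{\partial E_s}\frac{\nu_r}{\sqrt{1-\nu_r^2}}\dif\mc H^d,\qquad\text{so}\qquad\int_{\partial E_s}\frac{\dif\mc H^d}{\sqrt{1-\nu_r^2}}\ge|\Sp^d|\sqrt{\ell^2+\beta'^2}.
\]
For $|z|=\exp(s)$, we have $|z|^{2m}(1+|z|^{2m})^{-2}=T'(s)/(4m)$. The coarea formula now shows that $\beta$ is absolutely continuous and that
\[
\int_{\partial E}\frac{\dif\mc H^{2m}}{(1+|z|^{2m})^2}\ge\frac{|\Sp^d|}{4m}\int_\R T'\sqrt{\ell^2+\beta'^2}\dif s.
\]
It remains to show that the last integral is at least $2$.

Write $|\beta|=\int_0^\alpha\cos^d\vartheta\dif\vartheta$ with $\alpha\in[0,\pi/2]$. By the isoperimetric inequality on $\Sp^{2m}$, the boundary of $E_s$ is at least as large as that of a cap of the same volume. This says $\ell\ge\cos^d\alpha$. The function
\[
\alpha\mapsto\cos^{2d}\alpha+d\Bigl(\int_0^\alpha\cos^d\vartheta\dif\vartheta\Bigr)^2
\]
equals $1$ at $\alpha=0$. It is nondecreasing because $\int_0^\alpha\cos^d\vartheta\dif\vartheta\ge\cos^{d-1}\alpha\,\sin\alpha$. As $d=2m-1\le m^2$, we deduce $\ell^2+m^2\beta^2\ge1$. Hence $\gamma\coloneqq\min\{1,m|\beta|\}$ satisfies
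\begin{equation}\label{eq:gamma}
\gamma(0)=0,\qquad1-\gamma^2\le\ell^2,\qquad|\gamma'|\le m|\beta'|\quad\text{a.e.}
\end{equation}

Define $Q\coloneqq\sqrt{T^2(1-\gamma^2)+\gamma^2}$. This function is continuous, with $Q(0)=0$ and $Q(s)\to1$ as $s\to\pm\infty$. Away from $s=0$, it is positive and locally absolutely continuous. Since $1-T^2=T'/m$,
\[
QQ'=T'\Bigl(T\sqrt{1-\gamma^2}\cdot\sqrt{1-\gamma^2}+\gamma\cdot\frac{\gamma'}m\Bigr).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:gamma},
\[
|Q'|\le T'\sqrt{1-\gamma^2+\gamma'^2/m^2}\le T'\sqrt{\ell^2+\beta'^2}.
\]
Integrating over both half-lines, we conclude $\int_\R T'\sqrt{\ell^2+\beta'^2}\dif s\ge2$.
\end{proof}

\end{document}
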